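# The slow bond problem for the asymmetric simple exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the exclusion process on $\mathbb Z$ with right jump rate $1$ and left jump rate $q\in(0,1)$, and multiply both rates across one bond by $r<1$. We prove that the maximal current is strictly smaller than $(1-q)/4$, however close $r$ is to $1$. This was known for $q=0$, where the process is a last passage model. In place of that representation we use an inequality related to the nested duality of the multi-species process.

## 1. The problem and the result

Start the process with particles on all sites to the left of the slow bond and none to its right. Let $N_t$ be the net number of particles that have crossed this bond by time $t$. The limit $J(q,r)=\lim N_t/t$ exists by subadditivity, and $J(q,1)=(1-q)/4$.

**Previous results.** For $q=0$, Janowsky and Lebowitz [JL] asked whether $J(0,r)<1/4$ for every $r<1$. After partial results such as [Se], Basu, Sidoravicius and Sly [BSiS] proved that it is. Sarkar, Sly and Zhang [SSZ] showed that the loss of current vanishes faster than every power of $1-r$. Basu, Sarkar and Sly [BSaS] constructed the associated stationary measures. These proofs use last passage percolation.

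For $q>0$, strong defects reduce the current, since $J(q,r)\le r$. For weak defects the problem is stated as open in [BSaS, §1.2.1], in connection with a question of Liggett:

> "Our techniques do not apply as there is no known simple polymer representation for ASEP, and even the question whether or not a slow bond of arbitrarily small strength affects the asymptotic current is open."

To my knowledge it has remained open for every $q\in(0,1)$. We settle it.

**Theorem 1.** *For all $q,r\in(0,1)$, we have $J(q,r)<(1-q)/4$.*

**Corollary 2.** *Give one bond right rate $\alpha\in(0,1)$ and left rate $\beta\ge q\alpha$. From every initial configuration, $\limsup N_t/t\le J(q,\alpha)<(1-q)/4$ almost surely. Every stationary measure has current at most $J(q,\alpha)$.*

The proof gives no explicit lower bound on the loss of current.

**Method.** Franceschini, Kuan and Zhou [FKZ] construct unitary symmetries of the multi-species ASEP, each acting on two adjacent species. The resulting orthogonal duality is *nested*: it is the single-species $q$-Krawtchouk duality of [CFG], applied on the moving sublattice occupied by those two species.

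We work on a similar sublattice, formed by the discrepancies between coupled height functions. The required identity corresponds to the polynomial of degree one, and we verify it directly. It yields Lemma 3: a local change can influence a later height only if it is made at an almost optimal point of a variational problem.

This lets us show that the effects of rare defects add up (§4). Summed over all positions of the slow bond, the height lost in time $\tau$ is then at least $\theta\tau$ for some $\theta>0$ (§5). In §6 we collect such a loss from each of unboundedly many scales. Averaging over the position of the defect and adding over scales are ideas of [BSiS].

## 2. Setup and quoted results

Fix $q$ and put
$$v=\frac{1-q}{2},\qquad \rho=\frac{2\sqrt q}{1+q}\in(\sqrt q,1),\qquad \varepsilon=1-r.$$
In §§2–5, the constants $c,C$ depend only on $q$.

Particles live on $\mathbb Z+\frac12$. A *height function* $f:\mathbb Z\to\mathbb Z$ steps by $-1$ across a particle and by $+1$ across a hole.

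Each line $\{x\}\times\mathbb R$, $x\in\mathbb Z$, carries an independent Poisson process of *rings* of rate $1+q$. Each ring is independently *up* with probability $1/(1+q)$, and otherwise *down*. An up ring replaces $f(x)$ by $\min f(x\pm1)+1$. A down ring replaces it by $\max f(x\pm1)-1$. Independently, each ring is *marked* with probability $\varepsilon$. The *schedule* consists of the positions, times and marks of the rings, but not their directions.

Let $\Phi_{s,t}$ apply the rings in $(s,t]$. Let $\Phi^u_{s,t}$ do the same while ignoring the marked rings on line $u$; this is ASEP with a slow bond at $u$. Define
$$H(x,s;y,t)=\big(\Phi_{s,t}|\cdot-x|\big)(y),$$
define $H^u$ likewise, and call $G^u=H-H^u$ the *gain*.

The maps $\Phi$ and $\Phi^u$ are monotone, commute with adding constants, and preserve inclusion of particle sets. Hence $H$ and $H^u$ are 1-Lipschitz in $x$ and in $y$, and are at least $|x-y|$. Deleting one ring changes any height by at most 2. For time-ordered space-time points $a,p,b$,
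$$\Phi_{s,t}f(y)\le f(x)+H(x,s;y,t),\qquad H(a,b)\le H(a,p)+H(p,b),\tag{1}$$
and the same holds for $\Phi^u,H^u$. Inclusion of particle sets gives
$$y\mapsto H(x,s;y,t)-H(x',s;y,t)\ \text{ is nondecreasing when }x<x'.\tag{2}$$

By (1) and Kingman's theorem, $N_t/t\to J(q,r)$ almost surely and in $L^1$, where
$$2J(q,r)=\inf_{t>0}\ t^{-1}\,\mathbb E H^0(0,0;0,t).\tag{3}$$
Corollary 2 follows from Theorem 1, because $f\le f(0)+|\cdot|$ and extra down rings only lower heights.

We use three results about ASEP.

**(A) Censoring** [PW, Theorem 1.1]. In a monotone system started from its minimal state, omitting prescribed heat-bath updates makes the state stochastically smaller. On a finite interval, our rings are heat-bath updates for the weight $q^{-\sum_x f(x)/2}$, and a wedge is minimal. Consequently $H^u(a,b)$ is stochastically smaller than $H(a,b)$, and $J(q,r)$ is nondecreasing in $r$.

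**(B) One-point bounds** [ACG, Proposition B.1, step initial data]. For $t\ge1$, $|x|\le 3vt/2$ and $0\le z\le\sqrt t$,
$$\mathbb P\Big(\Big|H(0,0;x,t)-vt-\frac{x^2}{4vt}\Big|>zt^{1/3}\Big)\le Ce^{-cz}.$$
With a Poisson bound for larger $z$, this deviation is $O(t^{1/3})$ in $L^2$.

**(C) Scaling limit** [ACH, Theorem 1.1 and its space-time version]. Put $w_T=2(vT)^{2/3}$ and
$$\mathcal L_T(x,s;y,t)=(vT)^{-1/3}\big[vT(t-s)-H(\lfloor w_Tx\rfloor,sT;\lfloor w_Ty\rfloor,tT)\big].$$
Then $\mathcal L_T$ converges in law to the directed landscape $\mathcal L$ of [DOV]. The convergence is locally uniform in $(x,y)$, jointly for any countable set of pairs $s<t$.

Facts about $\mathcal L$ are quoted in §6.

**Conventions.** Given a large scale $N$, put $k=\lceil\log N\rceil^2$. The *box* is $\{|x|\le N^{10},\ 0\le t\le N\}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O_A(N^{-A})$ for every $A$, uniformly in $\varepsilon$ and the other parameters. Polynomially many such events hold simultaneously w.o.p.

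By Poisson bounds, w.o.p. the schedule is *tame*, meaning:

- each line $|x|\le3N^{10}$ has at most $k$ rings in each unit time interval of $[0,N]$;
- for $(y,t)$ in the box and $s\ge0$, the value $\Phi_{s,t}f(y)$ depends only on data at distance less than $N^2$ from $y$, whatever the directions and whichever rings are deleted.

A *block* is a pair $I=(a,b)=(x,s;y,t)$ of integer points whose duration $\tau=t-s$ is a power of 2. It is *admissible* if $|y-x|\le\tau^{0.67}$.

Let $F$ be the convex function equal to $v+z^2/(4v)$ on $[-v,v]$ and extended linearly along its tangents. Then $F(z)\le|z|$ for $|z|\ge3v/2$. By (B), tameness and $H\ge|x-y|$, w.o.p.
$$H(x,s;y,t)\ge(t-s)F\Big(\frac{y-x}{t-s}\Big)-Ck(1+t-s)^{1/3}\tag{4}$$
whenever $0\le s<t\le N$ and one endpoint is in the box. The matching upper bound holds when $|y-x|\le v(t-s)+1$.

Suppose $(a,b)$ is admissible with large duration $\tau$, and $p$ lies at an intermediate time at horizontal distance $m$ from the segment $ab$. Convexity then gives
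$$H(a,p)+H(p,b)-H(a,b)\ge c\min(m^2/\tau,\,m)-Ck\tau^{1/3}.\tag{5}$$

## 3. A variational formula

**Lemma 3.** *Fix the schedule. Let $f$ have a local minimum at $x$, and let $f^+=f+2\cdot\mathbf 1_{\{x\}}$. Put*
$$\Gamma=f(x)+H(x,s;y,t)-\Phi_{s,t}f(y)\ge0.$$
*Then, averaging over the directions of the rings,*
$$\mathbb E\big[\rho^{-\Gamma};\ \Phi_{s,t}f^+(y)\ne\Phi_{s,t}f(y)\big]\le1.$$

*Proof.* Only finitely many rings matter, so we work on a finite interval. Let $w=f(x)+|\cdot-x|$. Let $A$ be the set of particles of $f^+$ to the left of $x$. Let $A'$ consist of all sites to the left of $x$, together with the particles of $f^+$ to the right of $x$. The particle sets of $f$, $f^+$ and $w$ lie between $A$ and $A'$, and this remains true as all five evolve.

Regard $A'\setminus A$ as a new lattice, as in the labelling of second-class particles in [BaS]. Number its gaps consecutively, giving number 0 to the gap that initially contains $x$. Restricting the three configurations to this lattice gives height functions on the gaps. Initially they are
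$$\hat f^+(i)=-|i|,\qquad \hat f=\hat f^+-2\cdot\mathbf 1_{\{0\}},\qquad \hat w(i)=|i|-2.$$
At all times, differences of the original heights at $y$ equal the corresponding differences of the new heights at the gap containing $y$.

Call a ring *internal* if both adjacent sites belong to $A'\setminus A$. Other rings leave the three new height functions unchanged. An internal ring acts on them as an ordinary ring, and its direction has no effect on $(A,A')$. Condition on the whole trajectory of $(A,A')$. The directions of the internal rings are then still independent, with their original law.

Checking the possible values of $g(i\pm1)$ shows that one update $g\mapsto g'$ at $i$ satisfies
$$\mathbb E\,q^{g'(i)/2}=\frac\rho2\big(q^{g(i-1)/2}+q^{g(i+1)/2}\big).\tag{6}$$
This is Gärtner's identity [G]. Used on the moving lattice, it is a summed form of the nested duality of [FKZ] with one dual particle.

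Let $\delta(i)$ be the conditional expectation of $q^{\hat f(i)/2}-q^{\hat f^+(i)/2}$. Initially $\delta=(q^{-1}-1)\mathbf 1_{\{0\}}$. By (6), an update at $i$ replaces $\delta(i)$ by $\frac\rho2(\delta(i-1)+\delta(i+1))$.

Let $\bar w$ be the evolution of $|i|$ when every internal ring is treated as up. Induction on the updates gives
$$\delta\le(q^{-1}-1)\rho^{\bar w},\qquad \hat w\le\bar w-2.$$
Also $\hat f^+\le0$ at all times, since $-|i|$ is maximal given its boundary values.

Evaluate at time $t$, at the gap containing $y$. If $\hat f\ne\hat f^+$ there, then $\hat f^+=\hat f+2$. Since $\sqrt q\le\rho$ and $\hat f^+\le0$,
$$q^{\hat f/2}-q^{\hat f^+/2}=(q^{-1}-1)q^{\hat f^+/2}\ge(q^{-1}-1)\rho^{\hat f+2}.$$
Hence $\mathbb E[\rho^{\hat f+2-\bar w};\ \hat f\ne\hat f^+]\le1$. Finally, $\Gamma=\hat w-\hat f\le\bar w-2-\hat f$. ∎

A *raising* at time $s$ replaces the current height function by a larger one. The difference must be even, and at most $N^{20}$ on $|x|\le2N^{10}$. A raising may depend on the schedule and on the past, but not on later directions. The points $(x,s)$ where the function changes are the *raised points*.

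**Lemma 4.** *Fix a tame schedule. Let $f_t=\Phi_{s_0,t}f$, where $f$ is independent of the directions after time $s_0$. Let $\tilde f_t$ be the same evolution with at most $N^2$ raisings at prescribed times. W.o.p., whenever $(y,t)$ is in the box and $\tilde f_t(y)\ne f_t(y)$, some raised point $(x,s)$ with $s\le t$ satisfies*
$$f_s(x)+H(x,s;y,t)\le f_t(y)+k.$$

*Proof.* On $[y-N^2,y+N^2]$, split each raising into flips of local minima, by always raising a lowest point that still has to be raised. By tameness, flips at the two endpoints and values outside this interval are irrelevant.

Introduce the flips one at a time in chronological order. After each, compute the height at $(y,t)$ using the unmodified future. There are polynomially many flips, and Lemma 3 applies to each. So w.o.p. every flip that changes this height has $\Gamma\le k$. Just before the first such flip, the computed height is $f_t(y)$ and the current function is at least $f_s$. ∎

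Raising $f$ to $f+2$ gives an approximate variational formula: w.o.p.,
$$0\le\min_x\{f(x)+H(x,s;y,t)\}-\Phi_{s,t}f(y)\le k.\tag{7}$$

The *skeleton* $\gamma$ of a block $(a,b)$ is defined recursively. At the middle time choose the leftmost $p$ minimising $H(a,p)+H(p,b)$, and repeat in the two halves. This defines a point $\gamma_t$ at each integer time; we also write $\gamma_t$ for its space coordinate. The blocks arising in the recursion are the *sub-blocks*.

For a block $I=(x,s;y,t)$ of duration $\tau$ and $\varphi:\mathbb Z\to[0,1]$, put
$$W(I)=\{u:|u-x|\le3\tau^{0.67}\},\qquad D_\varphi(I)=\sum_{u\in W(I)}\varphi(u)G^u(I),\qquad D=D_1.$$

**Lemma 5.** *W.o.p. the following hold for all admissible $I=(a,b)=(x,s;y,t)$ in the box with $|x|\le N^9$ and duration $\tau\ge N^{1/2000}$.*

*(a) For integers $s\le t_1\le t_2\le t$,*
$$H(a,\gamma_{t_1})+H(\gamma_{t_1},\gamma_{t_2})+H(\gamma_{t_2},b)\le H(I)+k^2.$$
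*The $n$ sub-blocks $I'$ of any one generation satisfy $\sum H(I')\le H(I)+nk$. The skeleton stays within $2\tau^{0.67}$ of $x$, and sub-blocks of duration at least $N^{1/2000}$ are admissible.*

*(b) $G^u(I)\ge0$ for $u\notin W(I)$, and $\sum_u G^u(I)^-\le\tau^{1.01}$.*

*(c) For every $\varphi$, the sub-blocks $I'$ of a given duration $\tau'\ge N^{1/2000}$ satisfy*
$$D_\varphi(I)\ge\sum_{I'}D_\varphi(I')-Ck\,\tau\,(\tau')^{-0.33}.$$

*Proof.* (a) By (7), each bisection costs at most $k$. Reaching $t_1$ and $t_2$ takes at most $2\log_2N\le k$ bisections, after which we merge pieces using (1). By (5), the skeleton is within $Ck\tau^{2/3}=o(\tau^{0.67})$ of the segment $ab$. So the two halves are admissible, and we iterate.

(b) Ignoring only the marked *down* rings on line $u$ gives an upper bound for $H^u$. This is a sequence of raisings on line $u$. By Lemma 4 and (5), it has no effect at $b$ when $u\notin W(I)$. For the remaining $u$, (A) and (B) give $G^u(I)\ge-Ck\tau^{1/3}$.

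(c) The two halves satisfy $G^u(I)\ge G^u(I_1)+G^u(I_2)-k$, by (1) for $H^u$. Their windows lie in $W(I)$, because $4\cdot2^{-0.67}<3$. By (b),
$$D_\varphi(I)\ge D_\varphi(I_1)+D_\varphi(I_2)-Ck\tau^{0.67}.$$
Now sum over generations. ∎

## 4. Rare defects have additive effects

One deleted ring gains at most 2, while one use of (7) may cost $k$. We therefore need a way to separate deleted rings at no cost. The next two lemmas provide it.

**Lemma 6 (few near-minimisers).** *Let $h$ have simple random walk increments on an interval of length at most $N^{10}$. Let $g\not\equiv\infty$ be a deterministic function with values in $\mathbb R\cup\{\infty\}$. For $K\ge1$ let $\mathcal N=\{h+g\le\min(h+g)+K\}$. Then, for $d\ge1$,*
$$\mathbb E|\mathcal N|\le CK^2k,\qquad \mathbb E\big[|\mathcal N|;\ \operatorname{diam}\mathcal N>d\big]\le CK^3k^{3/2}d^{-1/2}.$$

*Proof.* Let $E_x$ be the event that $\mathcal N$ contains both $x$ and a point beyond $x+d$. Condition on all steps of $h$ except the $d$ steps following $x$, and let $S$ be the sum of these $d$ steps.

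On $E_x$, the minimum of $h+g$ beyond $x+d$ is within $K$ of $(h+g)(x)$. This confines $S$ to a fixed interval of length $2K$.

The event $\{x\in\mathcal N\}$ is increasing in the $d$ steps, so its probability given $S=s$ is nondecreasing in $s$. Thus, for $s\le\sqrt{kd}$,
$$\mathbb P(x\in\mathcal N,\ S=s)\le\mathbb P(x\in\mathcal N)\frac{\mathbb P(S=s)}{\mathbb P(S\ge s)}\le C\sqrt{k/d}\ \mathbb P(x\in\mathcal N).$$
The last step is an elementary binomial estimate. Larger values of $s$ have total probability at most $e^{-k/2}$.

Remove the conditioning, add the mirror-image event, and sum over $x$. Since $|\mathcal N|\ge1$, the negligible terms can be absorbed, and
$$\mathbb E\big[|\mathcal N|;\ \operatorname{diam}\mathcal N>2d\big]\le CK\sqrt{k/d}\ \mathbb E|\mathcal N|.$$
Choose $d$ of order $K^2k$ so that the coefficient is at most $1/2$. This gives the first claim. Substituting it back gives the second. ∎

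For the rest of this section, $L$ is a large power of $2^{2000}$, and
$$N=L,\qquad\varepsilon=L^{-1/1000},\qquad\sigma=L^{1/2000},\qquad d=k^{100},\qquad\kappa=L^{0.02}.$$

Let the *cut* $C_xf$ be the largest height function that agrees with $f$ on $[x-d,x+d]$. A cut is a raising.

Call a block $(x,t;y,t+\sigma)$ a *gate* if
$$H(x-d,t;\cdot,t+\sigma)-H(x+d,t;\cdot,t+\sigma)$$
is constant on $[y-d,y+d]$. The particle set of $C_xf$ lies between those of the wedges at $x-d$ and $x+d$. So, for a gate, the operator $C_y\Phi_{t,t+\sigma}C_x$ has *rank one*: up to an additive constant, its output does not depend on its input.

**Lemma 7.** *W.o.p., every chain of $k$ consecutive admissible blocks of duration $\sigma$ starting in the box contains a gate.*

*Proof.* The function $m(z)=\mathbb EH(0,0;z,\sigma)$ is convex by (2). Put $R=\lceil2\sigma^{0.67}\rceil$. By (B), $|m-v\sigma|\le C\sigma^{0.34}$ on $[-3R,3R]$. Hence the slopes of $m$ on $[-2R,2R]$ are $O(\sigma^{-0.33})$.

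The expected number of jumps in $[-R,R]$ of the monotone function $H(-d,0;\cdot,\sigma)-H(d,0;\cdot,\sigma)$ is therefore at most $Cd\sigma^{-0.33}$. Each jump spoils at most $2d$ values of $y$. So the expected number of admissible non-gates from a given point is at most $Cd^2\sigma^{-0.33}\le1/2$.

Disjoint time strips are independent. The expected number of chains without a gate from a given point is thus at most $2^{-k}$. ∎

For admissible $(x,0;y,L)$, let $\tilde D(x,y)$ be $D(x,0;y,L)$ truncated to $[-L^{1.01},L^{1.01}]$. For other pairs put $\tilde D=0$.

Let $h_0$ be a two-sided simple random walk with $h_0(0)=0$, independent of the rings, and let $h_t=\Phi_{0,t}h_0$. The Bernoulli$(1/2)$ product measure is stationary. So $h_t$ has simple random walk increments, and $\mathbb Eh_t(x)=vt$.

**Proposition 8.** *Let $g$ be deterministic, finite on a nonempty subset of $[-L^5,L^5]$, and $+\infty$ elsewhere. Put $Z=\min(h_L+g)$ and*
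$$\mathcal P=\{(x,y):h_0(x)+H(x,0;y,L)+g(y)\le Z+3\kappa\}.$$
*For large $L$, uniformly in $g$, w.o.p. $\mathcal P$ is nonempty and all its pairs are admissible. Moreover,*
$$\mathbb E\min_{\mathcal P}\tilde D\ge\varepsilon vL/2,$$
*where an empty minimum is read as $-L^{1.01}$.*

*Proof.* For $(x,y)\in\mathcal P$, (1) gives
$$h_0(x)+H(x,0;y,L)\le h_0(y)+H(y,0;y,L)+3\kappa.$$
By (4) and random walk bounds, w.o.p. this forces $|x-y|\le CkL^{2/3}$. So the pair is admissible.

Choose $\gamma_L$ minimising $h_L+g$, and then $\gamma_0$ minimising $h_0+H(\cdot,0;\gamma_L,L)$. By (7), this pair has value at most $Z+k$, so it belongs to $\mathcal P$. Let $\gamma$ be its skeleton. Define
$$g_t(x)=\min_y\{H(x,t;y,L)+g(y)\},\qquad e(x,t)=h_t(x)+g_t(x)-Z\ge0,$$
and, for integer $t$, let $\mathcal N_t=\{x:e(x,t)\le k^3\}$.

W.o.p. we have the following three facts.

- $\gamma_t\in\mathcal N_t$, by Lemma 5(a).
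- $e(x,\lfloor s\rfloor)\le e(x,s)+4k$ in the box, by tameness.
- $e(x,t)>3\kappa$ for integer $t$ and $|x|>L^6$, by $H\ge|x-y|$ and random walk bounds.

Since $h_t$ and $g_t$ are independent, Lemma 6 applies to $\mathcal N_t$. All pathwise statements below hold on one event of overwhelming probability, and counts are taken on that event.

**Step 1: the mean effect of single rings.** For a ring, let $\Delta$ be $Z$ minus the value of $Z$ after that ring alone is deleted. Let $\Psi_s(f)=\mathbb E\min(\Phi_{s,L}f+g)$, and let $\mathcal G$ be the generator of the height process. The Mecke formula gives
$$\mathbb E\sum_{\text{rings}}\Delta=\int_0^L\mathbb E\,\mathcal G\Psi_s(h_s)\,ds.$$
The function $\Psi_s(f)-f(0)$ depends only on the particle configuration, and its dependence on distant sites is summable. By stationarity it contributes zero. The function $f(0)$ contributes $v$. Hence $Y=\sum_{\text{marked}}\Delta$ satisfies
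$$\mathbb EY=\varepsilon vL.\tag{8}$$
By finite speed of propagation, $\mathbb EY^2\le L^C$. So discarding an event of negligible probability changes (8) by $o(1)$.

**Step 2: invisible modifications.** A *pin* at integer time $t$ is the rank-one operator $f\mapsto f(\gamma_t)+|\cdot-\gamma_t|$. The *final value* of a modified evolution $\tilde h$ is $\min(\tilde h_L+g)$.

Take as reference evolution either $h$ with one ring deleted, or $h$ with an optional opening pin and an optional closing pin. Its final value is at most $Z+2k^2$, by Lemma 5(a). After the opening pin and before the closing pin, perform raisings of the following kinds:

- at most four cuts;
- ignoring the marked down rings of one line during a time interval;
- restoring the deleted ring, if it is up.

Given the schedule, there are only polynomially many such specifications, counting all possible positions of pins and cuts. So Lemma 4 holds for all of them simultaneously, and we may choose among them using the future. We claim:

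$(*)$ *If every raised point $(x,s)$ has $x\notin\mathcal N_{\lfloor s\rfloor}$, the final value equals that of the reference evolution.*

To see this, apply Lemma 4 at the closing pin, or at an optimal $y$ for the reference evolution if there is no closing pin. Pins only raise $h$, and deleting a ring changes $h$ and $H$ by at most 2. By (1), a change of final value therefore produces a raised point with $e(x,s)\le2k^2+k+4$. Then $x\in\mathcal N_{\lfloor s\rfloor}$, which proves $(*)$.

Call a marked ring $(u,s)$ *active* if $u\in\mathcal N_{\lfloor s\rfloor}$. By $(*)$, inactive marked rings have $\Delta=0$.

**Step 3: most active rings are well separated.** Let $t$ be an integer and $i=\lfloor t/\sigma\rfloor$. Consider the time $t$ together with the times $j\sigma$ for $i-k\le j\le i+k+1$. Call $t$ *regular* if all these times lie in $(0,L)$ and $\operatorname{diam}\mathcal N\le d$ at each of them.

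An active ring $(u,s)$ is *good* if $\lfloor s\rfloor$ is regular and line $u$ has no other marked ring within time $3k\sigma$. Otherwise it is *bad*. Let $B_u$ be the number of bad rings on line $u$, and let $B=\sum_uB_u$.

Lemma 6 gives $\mathbb E|\mathcal N_t|\le Ck^7$. For $t$ at distance more than $(k+2)\sigma$ from $0$ and $L$, split according to whether $\operatorname{diam}\mathcal N_t>k^{30}$. Lemma 6 then gives
$$\mathbb E\big[|\mathcal N_t|;\ t\text{ irregular}\big]\le k^{-4}+Ck^{30}\cdot k\cdot k^{11}d^{-1/2}\le Ck^{-4}.$$
The marks are independent of the sets $\mathcal N_t$. Accounting for irregular times, times near the ends, and nearby marks, we get
$$\mathbb EB\le C\varepsilon k\big(Lk^{-4}+k\sigma\cdot k^7+Lk^7\cdot\varepsilon k^2\sigma\big)\le C\varepsilon Lk^{-3}.\tag{9}$$

**Step 4: additivity.** Fix $u$. We show that
$$G^u(\gamma_0,\gamma_L)\ge\sum_{\text{good rings on line }u}\Delta\ -\ Ck^2(1+B_u).\tag{10}$$

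Insert pins at times $0$ and $L$, and at the two integer times adjacent to each bad ring on line $u$.

For each good ring $(u,s)$, put $i=\lfloor s/\sigma\rfloor$. By Lemma 7, one of the $k$ skeleton blocks of duration $\sigma$ before time $i\sigma$ is a gate. So is one of the $k$ such blocks after time $(i+1)\sigma$. Insert the cuts of these two gates. The gates contain no marked ring of line $u$. By regularity, their cuts raise only points outside the sets $\mathcal N_t$.

We obtain rank-one operators $P_0,\dots,P_m$ in chronological order, with non-overlapping time intervals. Define three kinds of final value:

- $Z_*$: all the $P_i$ are inserted, and all marked rings on line $u$ are ignored;
- $Z_i$: only $P_{i-1}$ and $P_i$ are inserted, and marked rings on line $u$ are ignored only between them;
- $Z(P_i)$: only $P_i$ is inserted, and no ring is ignored.

Write $P_if=\lambda_i(f)+w_i$, with $\lambda_i$ scalar and $w_i$ a fixed function. Let $a_i$ be $\lambda_i$ of the unmodified incoming profile. Let $b_i$ be the final value obtained from $w_i$ by the unmodified dynamics. Let $c_i=\lambda_i(\Phi^uw_{i-1})$, where $\Phi^u$ runs between the two operators. Then
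$$Z_*=a_0+\sum_{i=1}^mc_i+b_m,\qquad Z_i=a_{i-1}+c_i+b_i,\qquad Z(P_i)=a_i+b_i\ge Z.$$
Consequently,
$$Z_*-Z\le\sum_{i=1}^m(Z_i-Z).\tag{11}$$

There are three cases for the interval between $P_{i-1}$ and $P_i$.

1. It contains a good ring of line $u$. This is its only marked ring on that line. Apply $(*)$ with this ring deleted to get $Z_i=Z-\Delta$.
2. It contains a bad ring of line $u$. It is then a unit interval between two pins, so $Z_i\le Z+2k^2+2k$.
3. It contains no active ring of line $u$. Bound $Z_i$ from above by ignoring only the marked down rings, and apply $(*)$. This gives $Z_i\le Z$ if both operators are gates, and $Z_i\le Z+2k^2$ otherwise.

At most $2+3B_u$ intervals are adjacent to a pin. Pins and cuts only raise heights, and $e\ge0$, so
$$Z_*\ge h_0(\gamma_0)+H^u(\gamma_0,\gamma_L)+g_L(\gamma_L)\ge Z-G^u(\gamma_0,\gamma_L).$$
Together with (11), this proves (10).

**Step 5: conclusion.** Apply Lemma 6 with $K=3\kappa$ to $h_0+g_0$ and to $h_L+g$. Outside an event of probability at most $L^{-0.08}$, every $(x,y)\in\mathcal P$ is within $L^{0.3}$ of $(\gamma_0,\gamma_L)$ in both coordinates. Then $G^u(x,0;y,L)\ge G^u(\gamma_0,\gamma_L)-4L^{0.3}$.

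Good rings lie within $d$ of the skeleton, so their lines belong to $W(x,0;y,L)$. Summing (10) over this window gives
$$D(x,0;y,L)\ge\sum_{\text{good}}\Delta-Ck^2B-CL^{0.97}.$$
The right side is at most $CkdL\le L^{1.01}$, so it is also a lower bound for $\tilde D(x,y)$. Moreover, $\sum_{\text{good}}\Delta\ge Y-2B$. By (8) and (9),
$$\mathbb E\min_{\mathcal P}\tilde D\ge\varepsilon vL-C\varepsilon L/k-CL^{0.97}-CL^{1.01-0.08}.$$
Since $\varepsilon L=L^{0.999}$, this is at least $\varepsilon vL/2$ for large $L$. ∎

## 5. A linear total gain at arbitrarily large scales

**Proposition 9.** *Let $L$ be a sufficiently large power of $2^{2000}$. Put $\varepsilon=L^{-1/1000}$, $\theta=\varepsilon v/8$ and $\tau_m=L^{4\cdot2^m}$. For every $m\ge0$, every admissible block $I$ of duration $\tau_m$ satisfies*
$$\mathbb P\big(D(I)<\theta\tau_m\big)\le\tau_m^{-10}.$$

*Proof.* **The first scale.** We penalise gains and compare passage times, in the spirit of [BK]. Let $n=L^3$, $T=nL$ and $\lambda=L^{-0.99}$, so that $|\lambda\tilde D|\le\kappa$. By translation, take $I=(x_0,0;0,T)$.

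Let $H_j$ and $\tilde D_j$ refer to the time strip $[jL,(j+1)L]$. Put
$$K_j(x,y)=\min\{H_j(x,y),\,|x-y|+5L\}+\lambda\tilde D_j(x,y).$$
W.o.p. the truncation of $H_j$ has no effect for $|y|\le L^5$. Set $V_n(0)=0$ and
$$V_j(x)=\min_y\{K_j(x,y)+V_{j+1}(y)\}\qquad\text{for }|x|\le(n-j)L.$$
All other values of the $V_j$ are $+\infty$. Let $U_j=\min(h_{jL}+V_j)$.

The function $V_{j+1}$ is independent of everything up to time $(j+1)L$. So Proposition 8 applies in strip $j$, with $g=V_{j+1}$ and $Z=U_{j+1}$.

W.o.p., testing the pair $(\gamma_0,\gamma_L)$ from its proof gives $U_j\le U_{j+1}+k+\kappa$. Hence a pair attaining $U_j$ belongs to $\mathcal P$. By (1),
$$U_j\ge U_{j+1}+\lambda\min_{\mathcal P}\tilde D_j.$$
The difference $U_j-U_{j+1}$ has polynomially bounded second moment, so the exceptional event contributes $o(1)$ to its mean. Since $\mathbb EU_n=vT$ and $\mathbb Eh_0(x_0)=0$,
$$\mathbb EV_0(x_0)\ge\mathbb EU_0\ge vT+n(\lambda\varepsilon vL/2-1).$$

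Changing one strip changes $V_0(x_0)$ by at most $7L$. By the bounded differences inequality, w.o.p. $V_0(x_0)$ is within $n$ of its mean.

On the other hand, test $V_0(x_0)$ on the skeleton of $I$, whose sub-blocks of duration $L$ we call $I_j$. Lemma 5(a), with $N=T$, and (B) give
$$V_0(x_0)\le vT+CT^{0.34}+Cnk+\lambda\sum_j\tilde D(I_j).$$
Here $\lambda\varepsilon L=L^{0.009}\gg k$ and $T^{0.34}\ll n$. Thus $\sum_j\tilde D(I_j)\ge\varepsilon vT/3$ w.o.p. By Lemma 5(b), $D(I_j)\ge\tilde D(I_j)$. Lemma 5(c) now gives, w.o.p.,
$$D(I)\ge\varepsilon vT/3-CkTL^{-0.33}\ge2\theta T.$$

**Induction.** Suppose the assertion holds at $\tau=\tau_m$ with a constant $\theta_m$ in place of $\theta$, where $\theta_0=2\theta$. Let $I$ have duration $T=\tau^2$, and take $N=T$.

Call one of its $\tau$ time strips of duration $\tau$ *deficient* if it contains an admissible block of duration $\tau$ with $D<\theta_m\tau$, starting within horizontal distance $T^{0.7}$ of the start of $I$. A strip has at most $\tau^3$ candidate blocks, so it is deficient with probability at most $\tau^{-7}$. The strips are independent. Four or more are therefore deficient with probability at most $\tau^{-24}=T^{-12}$.

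Otherwise, Lemma 5(b) and (c) give, w.o.p.,
$$D(I)\ge(\tau-3)\theta_m\tau-3\tau^{1.01}-CkT\tau^{-0.33}\ge(\theta_m-\tau^{-0.3})T.$$
So we may take $\theta_{m+1}=\theta_m-\tau_m^{-0.3}$. All estimates are uniform in $\varepsilon$, so one large $L$ works for every $m$. Finally, $\sum_m\tau_m^{-0.3}\le2L^{-1.2}<\theta$. ∎

## 6. Accumulating the gain over scales

Fix $L$, $\varepsilon$ and $\theta$ as in Proposition 9. The directed landscape is a maximisation model, with a reverse triangle inequality. We use the following facts from [DSV, Lemmas 2.7, 3.1, 3.3 and Theorem 1.1].

**(L1)** Almost surely, geodesics exist between all time-ordered pairs of points, and are unique between rational points. Geodesics over the same time interval whose endpoints are strictly ordered are weakly ordered.

**(L2)** Almost surely, every sequence of geodesics over a fixed time interval with convergent endpoints has a subsequence converging uniformly to a geodesic. If the endpoints are rational, this subsequence eventually coincides with its limit on each compact interior time interval.

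**(L3)** Let $\pi$ be the geodesic from $(0,0)$ to $(0,1)$. For an interval $I=[t,t']$, let $X_I$ maximise $\mathcal L(0,0;x,t)+\mathcal L(x,t';0,1)$. Translate $(X_I,t)$ to the origin, and divide time, space and weight by $|I|$, $|I|^{2/3}$ and $|I|^{1/3}$. This gives a landscape $\mathcal L_I$ and a path $\pi_I$ on $[0,1]$. As $|I|\to0$ with $I\subset[1/4,3/4]$,
$$(\mathcal L_I,\pi_I(0),\pi_I(1))\Rightarrow(\mathcal L,X,Y).$$
Here $(X,Y)$ is the unique maximiser of
$$(\mathsf B-\mathsf R)(x)+\mathcal L(x,0;y,1)-(\mathsf B+\mathsf R)(y),$$
where $\mathsf B$ is a two-sided Brownian motion, $\mathsf R$ is a two-sided Bessel-3 process, and $\mathsf B,\mathsf R,\mathcal L$ are independent.

A *route* is a sequence $\mathbf p=(p_0,\dots,p_j)$ of rational points from $(0,0)$ to $(0,1)$ whose consecutive times bound dyadic intervals. Let $\pi_{\mathbf p}$ be the concatenation of the geodesics between these points. Its *deficit* is
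$$\operatorname{def}(\mathbf p)=\mathcal L(0,0;0,1)-\sum_i\mathcal L(p_{i-1};p_i).$$
For Lipschitz, compactly supported $\varphi:\mathbb R\to[0,1]$, put
$$\Lambda_T(\varphi)=\frac1{2vT}\sum_u\varphi(u/w_T)\,G^u(0,0;0,T).$$

**Lemma 10.** *Along a subsequence of the scales $T=\tau_{m+1}$, the particle systems can be coupled with $\mathcal L$ so that almost surely, for all $\mathbf p$ and $\varphi$,*
$$\Lambda(\varphi):=\liminf_T\Lambda_T(\varphi)\ge\theta\int_0^1\varphi(\pi_{\mathbf p}(t))\,dt-\operatorname{def}(\mathbf p)\int_{\mathbb R}\varphi.\tag{12}$$

*Proof.* By (C) and Skorokhod's theorem, we may assume that $\mathcal L_T\to\mathcal L$ almost surely at all pairs of dyadic times.

*Skeletons converge to geodesics.* Fix consecutive points $a,b$ of a route, joined by the geodesic $\pi_{ab}$. The corresponding block is admissible for large $T$. Put $\tau=\sqrt T=\tau_m$. Let $\gamma^T$ be its skeleton, interpolated linearly between multiples of $\tau$ and then rescaled.

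Fix an intermediate time $t$, and put $f_T(z)=\mathcal L_T(a;z,t)+\mathcal L_T(z,t;b)$. Lemma 5(a) and the two bounds at (4) show that w.o.p.
$$f_T(\gamma^T(t))\ge\mathcal L_T(a;b)-o(1).$$
By (C), $f_T$ converges locally uniformly in law to a function $f$ whose almost surely unique maximiser is $\pi_{ab}(t)$.

We check that $\gamma^T(t)$ is tight. Shift $a,b$ to the right by $M$ to get $a',b'$, with corresponding functions $f_T',f'$. With probability tending to one as $M\to\infty$, the maximiser $z'$ of $f'$ exceeds $\pi_{ab}(t)$. By (2) and (1), for all $z\ge z'$,
$$f_T(z)-f_T(z')\le f'_T(z)-f'_T(z')\le\mathcal L_T(a';b')-f_T'(z')\to0.$$
Since $f(z')<\max f$, this excludes $\gamma^T(t)\ge z'$ in the limit. The left side is symmetric.

Thus $\gamma^T(t)$ converges in law to $\pi_{ab}(t)$, jointly with the landscape. The limit is a function of $\mathcal L$, so the convergence holds in probability in our coupling. By Fubini's theorem and a diagonal subsequence, almost surely $\int(|\gamma^T-\pi_{ab}|\wedge1)\,dt\to0$ for all such pairs $a,b$.

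*The gain along a route.* By Proposition 9 and Borel–Cantelli, eventually $D\ge\theta\tau$ for all admissible blocks of duration $\tau$ that start at a time in $\tau\mathbb Z\cap[0,T]$ and at a position $|x|\le T^{0.7}$. Eventually the conclusions of Lemma 5 hold as well, with $N=T$.

Let $\varphi_T=\varphi(\cdot/w_T)$. For each such block $I'$, Lemma 5(b) gives
$$D_{\varphi_T}(I')\ge\theta\tau\min_{W(I')}\varphi_T-\tau^{1.01}\operatorname*{osc}_{W(I')}\varphi_T.$$
The oscillation is $O(\tau^{0.67-4/3})$, so the last term is $o(\tau)$. By Lemma 5(b) and (c), the block $I_{ab}$ corresponding to $a,b$ satisfies
$$\sum_u\varphi_T(u)G^u(I_{ab})\ge\theta T\int\varphi(\pi_{ab}(t))\,dt-o(T).$$
By (1) for $H^u$, uniformly in $u$,
$$G^u(0,0;0,T)\ge\sum_iG^u(I_{p_{i-1}p_i})-(vT)^{1/3}\big(\operatorname{def}(\mathbf p)+o(1)\big).$$
Sum against $\varphi_T$, and use $w_T(vT)^{1/3}=2vT$ and $2v\le1$. ∎

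Given parameters $\ell$, $\delta>0$, $R>|\ell|+\delta$ and a dyadic interval $[s,s']\subset(0,1)$, put
$$\eta=\frac{\theta(s'-s)}{4R+2}.$$
Call $(x,y)$ *favourable* for a landscape if both of the following hold:

1. All geodesics from $(x,0)$ to $(y,1)$ stay in $(-R,\ell-\delta)$.
2. There are points $p,p'$ at times $s,s'$ such that all geodesics from $p$ to $p'$ stay in $(\ell+\delta,R)$, and
$$\mathcal L(x,0;p)+\mathcal L(p;p')+\mathcal L(p';y,1)>\mathcal L(x,0;y,1)-\eta.$$

So a favourable pair has a cheap detour through a region that its geodesic avoids. Call a time interval $I$ favourable if $(\pi_I(0),\pi_I(1))$ is favourable for $\mathcal L_I$.

**Lemma 11.** *There are deterministic parameters and $p_*>0$ such that every sufficiently short $I\subset[1/4,3/4]$ is favourable with probability at least $p_*$.*

*Proof.* *An exact tie.* For rational $x$, let $M(x)$ be the maximum of the geodesic from $(x,0)$ to $(x,1)$. By (L1), $M$ is nondecreasing. By translation invariance, $M(x)\to-\infty$ as $x\to-\infty$. The geodesic is not almost surely constant, so by reflection symmetry $M(0)>0$ with positive probability. On this event let
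$$x_*=\inf\{x\in\mathbb Q:M(x)=M(0)\}\in(-\infty,0].$$

Use (L2) to take limits along rationals tending to $x_*$, first from within this set and then strictly from below. We obtain geodesics $\pi^+$ and $\pi^-$ from $(x_*,0)$ to $(x_*,1)$, with $\max\pi^+=M(0)$.

Near its endpoints, $\pi^-$ is close to $x_*<M(0)$. On the remaining compact time interval it coincides with a geodesic whose maximum is less than $M(0)$. Hence $\max\pi^-<\max\pi^+$.

*Choice of parameters.* Choose rational $\ell$ and $\delta>0$ with $\max\pi^-<\ell-\delta$ and $\ell+\delta<\max\pi^+$. By (L2), the geodesics from $(x_*,0)$ to $(x_*,1)$ are equicontinuous. Every geodesic between two points of $\pi^+$ extends to one of them. So, for a short dyadic interval $[s,s']$ containing a time at which $\pi^+$ is maximal, all geodesics from $(\pi^+(s),s)$ to $(\pi^+(s'),s')$ stay above $\ell+\delta$.

Take a large integer $R$. By (L1), (L2) and continuity of $\mathcal L$, all pairs with $x,y<x_*$ sufficiently close to $x_*$ are favourable.

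There are only countably many choices of parameters and of rational rectangles. So there are deterministic parameters, an open rectangle $O$, and an event $\mathcal A$ of positive probability on which all pairs in $O$ are favourable.

*Steering the endpoints.* Pick $(x_0,y_0)\in O$ with $x_0,y_0,0$ distinct. Let $\psi$ be smooth and compactly supported, with $\psi(0)=0$, a unique maximum at $x_0$ and a unique minimum at $y_0$. If $\mathsf B$ is replaced by $\mathsf B+n\psi$ in (L3), the maximiser tends to $(x_0,y_0)$ as $n\to\infty$. By the Cameron–Martin theorem,
$$\mathbb P\big(\mathcal L\in\mathcal A,\ (X,Y)\in O\big)>0.$$

The point $X_I$ is independent of the landscape during $I$. So $\mathcal L_I$ has exactly the law of $\mathcal L$ on $[0,1]$. We may therefore approximate $\mathbf 1_{\mathcal A}(\mathcal L_I)$ in $L^1$ by bounded continuous functions of $\mathcal L_I$, uniformly in $I$. Now (L3) and the portmanteau theorem prove the lemma. ∎

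### Proof of Theorem 1

By (A), it suffices to treat $r=1-\varepsilon$ for the arbitrarily small values of $\varepsilon$ allowed in Proposition 9.

Choose $R_0$ with $\mathbb P(\max|\pi|>R_0)\le p_*/2$. Let $\varphi_0:\mathbb R\to[0,1]$ be Lipschitz, compactly supported, and equal to 1 on $[-R_0-1,R_0+1]$. The trivial route in (12) gives $\Lambda(\varphi_0)\ge0$. We first show that
$$\mathbb E\Lambda(\varphi_0)=\infty.\tag{13}$$

Fix a Lipschitz function $\chi$ with $\mathbf 1_{[\ell+\delta,R]}\le\chi\le\mathbf 1_{[\ell,R+1]}$. For a favourable interval $I$, put
$$\chi_I(x)=\chi\big((x-X_I)/|I|^{2/3}\big).$$
Every point of its support is at distance between $\delta|I|^{2/3}$ and $(2R+1)|I|^{2/3}$ from every point of $\pi(I)$.

Choose an integer $n_0$ with $(2R+1)2^{-2n_0/3}<\delta$. Consider only dyadic intervals in $[1/4,3/4]$ of length $2^{-jn_0}$, with $j$ large. If $I'\subsetneq I$ are two favourable intervals of this kind, the distance bounds give $\chi_I\chi_{I'}=0$.

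Work on the event $\max|\pi|\le R_0$, so that $\varphi_0\chi_I=\chi_I$. Let $\mathcal F$ be any finite family of these favourable intervals. For each $I\in\mathcal F$, fix the two points of its detour. By (L2) and continuity, we may take them rational. The geodesic $\zeta_I$ between them has duration $(s'-s)|I|$ and stays where $\chi_I=1$. The detour costs less than $\eta|I|^{1/3}$.

For $S\subset\mathcal F$, put
$$\varphi_S=\varphi_0\prod_{I\in S}\chi_I\prod_{I\in\mathcal F\setminus S}(1-\chi_I).$$
Then $\sum_S\varphi_S=\varphi_0$ and $\sum_{S\ni I}\varphi_S=\chi_I$.

If $\varphi_S\not\equiv0$, the intervals in $S$ have disjoint interiors. Follow $\pi$, taking the detour in each $I\in S$. Subdivide this path at dyadic times, keeping each $\zeta_I$ as one piece, and move the other subdivision points to nearby rationals. Applying (12) to the resulting route gives
$$\Lambda(\varphi_S)\ge\sum_{I\in S}\Big(\theta\int\varphi_S(\zeta_I(t))\,dt-\eta|I|^{1/3}\int_{\mathbb R}\varphi_S\Big).$$
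As a lower limit of linear functionals, $\Lambda$ is superadditive. Summing over $S$ gives
$$\Lambda(\varphi_0)\ge\sum_{I\in\mathcal F}\big(\theta(s'-s)-\eta(2R+1)\big)|I|=\frac{\theta(s'-s)}2\sum_{I\in\mathcal F}|I|.$$
By Lemma 11, at each of infinitely many scales the expected total length of favourable intervals, on the event $\max|\pi|\le R_0$, is at least $p_*/4$. This proves (13).

Now suppose that $J(q,r)\ge(1-q)/4=v/2$. By (3), $\mathbb EH^u(u,-T;u,2T)\ge3vT$. For $u/w_T\in\operatorname{supp}\varphi_0$, (1), (A) and (B) give
$$\mathbb EH^u(0,0;0,T)\ge3vT-\mathbb EH(u,-T;0,0)-\mathbb EH(0,T;u,2T)\ge vT-O(T^{1/3}).$$
Since $\mathbb EH(0,0;0,T)\le vT+O(T^{1/3})$, it follows that $\sup_T\mathbb E\Lambda_T(\varphi_0)<\infty$.

By (A) and (B) again, $T^{-1/3}G^u(0,0;0,T)^-$ is bounded in $L^2$, uniformly in $u$ and $T$. So the negative parts of $\Lambda_T(\varphi_0)$ are uniformly integrable. Fatou's lemma gives $\mathbb E\Lambda(\varphi_0)<\infty$, contradicting (13). Hence $J(q,r)<(1-q)/4$. ∎
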